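\documentclass[oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Tbar}{\overline{\Theta}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SO}{SO}

\title[Tameness and Ahlfors finiteness for convergence groups]{Tameness and Ahlfors finiteness for convergence groups on the $2$--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove topological versions of Ahlfors' finiteness theorem and of Bonahon's theorem on geometric tameness. Let $G$ be a one-ended convergence group on $S^2$ with a finite classifying space and no parabolic elements. We show that $G$ acts cocompactly on its ordinary set, so that it has no wandering domains. Each end of the quotient of the space of triples either is geometrically finite or has an ending lamination. No geometric finiteness and no regularity of the homeomorphisms is assumed.
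\end{abstract}

\maketitle

\section{Introduction}

The convergence groups of Gehring--Martin \cite{GM} are groups of homeomorphisms with the north--south dynamics of a Kleinian group. Martin--Skora conjectured that on $S^2$ this dynamical property accounts for the whole theory: each convergence group should be an equivariant monotone quotient of a Kleinian group \cite[Conj.~6.2]{MS}. Hruska--Walsh showed that, for torsion-free groups, the geometrically finite case of this conjecture is equivalent to the Cannon conjecture \cite[Thm.~8.4]{HW}. A proof of the Cannon conjecture has since been given in \cite{OAI}.

This article concerns actions that are not known to be geometrically finite. For Kleinian groups, that part of the theory rests on Ahlfors' finiteness theorem \cite{Ahl} and on Bonahon's description of ends \cite{Bon}. The first is proved by complex analysis, and the second by the geometry of hyperbolic $3$--manifolds. A group of homeomorphisms of $S^2$ comes with neither a conformal structure nor a $3$--manifold. Even when a $3$--manifold is available, the topological approach to Ahlfors' theorem \cite{KSh} does not control the discs in the quotient of the ordinary set, so it does not exclude wandering domains. We show that both theorems are nevertheless consequences of the convergence property.

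\begin{thm}[Ahlfors finiteness]
\label{thm:Ahlfors}
Let $G<\Homeo(S^2)$ be a one-ended convergence group with no parabolic elements, and let $\Omega$ be its ordinary set. Assume that some finite index subgroup of $G$ has a finite classifying space. Then $\Omega/G$ is compact. In particular, no component of $\Omega$ is wandering.
\end{thm}

The hypothesis on classifying spaces holds for every group isomorphic to a finitely generated Kleinian group, and for every virtually torsion-free hyperbolic group.

Our substitute for the hyperbolic $3$--manifold is the $6$--manifold $M=\Theta/G$, where $\Theta$ is the space of ordered triples of distinct points of $S^2$. Triples converging to a point of $\Omega$ project to a sequence converging to an end of $M$, and we say that the point \emph{faces} that end. An end is \emph{geometrically finite} if every sequence converging to it has a subsequence with lifts converging to a point of $\Omega$. If $\alpha\in G$ has fixed points $\alpha^\pm$, the role of its axis is played by the annulus
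\[
  A(\alpha)=\bigl\{(\alpha^-,\alpha^+,z) \bigm| z\ne\alpha^\pm\bigr\}\subset\Theta .
\]
A sequence $(\alpha_n)$ \emph{exits} an end if the images of the $A(\alpha_n)$ converge to that end.

\begin{thm}[Geometric tameness]
\label{thm:tame}
Let $G<\Homeo^+(S^2)$ be a one-ended convergence group with no parabolic elements and with a finite classifying space. Then $M$ has finitely many ends, and the stabilizer of a lift of each end $E$ is the fundamental group of a closed orientable hyperbolic surface $\Sigma_E$. Exactly one of the following holds.
\begin{enumerate}
\item The end $E$ is geometrically finite, and the points facing it form a single component of $\Omega/G$, homeomorphic to $\Sigma_E$.
\item No point of $\Omega$ faces $E$, and some sequence of simple closed curves on $\Sigma_E$ exits $E$.
\end{enumerate}
In the second case there is a minimal filling geodesic lamination $\lambda_E$ on $\Sigma_E$ with the following property. If closed curves on $\Sigma_E$ exit the corresponding end of $\Theta/\pi_1\Sigma_E$, then every projective limit of these curves is a geodesic current with support $\lambda_E$.
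\end{thm}

We deduce a version of Bers' area inequality, whose equality case detects geometric finiteness.

\begin{cor}
\label{cor:Bers}
Let $G$ be as in Theorem~\ref{thm:tame}, with $\Omega\ne\varnothing$. Then $|\chi(\Omega/G)|\le 2|\chi(G)|$. Equality holds if and only if $G$ is geometrically finite, and in that case $G$ is covered by a Kleinian group.
\end{cor}

\begin{cor}
\label{cor:surface}
Suppose a closed orientable surface group of genus at least two acts on $S^2$ as an orientation preserving convergence group without parabolics. Then $\Omega$ is a union of at most two invariant discs. If there are two, the action is topologically conjugate to a Kleinian action.
\end{cor}

Only the last assertion of Corollary~\ref{cor:Bers} depends on \cite{OAI}.

These results fall short of the Martin--Skora conjecture for the groups considered. We construct the end invariants that the conjecture predicts, but we do not show that an action with a degenerate end is determined by them. We also do not treat parabolics or free products.

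The proof runs as follows. A duality argument in the manner of Kapovich--Kleiner \cite{KK} reduces both theorems to the case of a surface group, where $M$ has an upper and a lower end. From there we follow Bonahon's overall plan, but his estimates rely on curvature bounds and the Margulis lemma, and each must be replaced. If the upper end is not geometrically finite, we find a geodesic current whose typical geodesic has both of its ends converging to one point of $S^2$. A parity computation on the sphere shows that two such geodesics cannot cross, so the current is a lamination. Next we show that simple curves near this lamination lie on triangulated surfaces exiting the end. Here a count of disjoint arcs takes the place of Thurston's compactness theorem for pleated surfaces \cite{Thu}. Finally, these surfaces would have to separate the orbit of $G$ from any point of $\Omega$ facing the end, and we show that they cannot.

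Currents associated to actions of hyperbolic groups are also studied by Minsky--Wang \cite{MW}. For a given sphere-filling curve, Calegari--Loukidou \cite{CL} prove an unlinking statement similar in spirit to Lemma~\ref{lem:linking}; in our setting no such curve is available.

Section~\ref{sec:viewpoints} develops some elementary consequences of the convergence property. Section~\ref{sec:ends} describes the ends of $M$ homologically. The lamination is constructed in Section~\ref{sec:lamination}, and the exiting surfaces in Section~\ref{sec:simple}. Section~\ref{sec:ordinary} shows that no ordinary point faces a degenerate end. The results stated above are proved in Section~\ref{sec:applications}.

\section{Convergence groups and viewpoints}
\label{sec:viewpoints}

In this section we fix notation and prove three lemmas that stand in for hyperbolic geometry. See \cite{GM,Tuk,Bow99} for the background facts. Until Section~\ref{sec:applications}, $G<\Homeo^+(S^2)$ is a convergence group in which every nontrivial element is loxodromic.

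The space $\Theta$ has a metrizable compactification $\Tbar=\Theta\cup S^2$, in which triples approach $p$ when two of their coordinates do. Fix a metric $d$ on $\Tbar$ and a point $o\in\Theta$. By compactness, for each $\epsilon>0$ there is $\rho(\epsilon)>0$ such that a triple having two coordinates within $\rho(\epsilon)$ of each other is within $\epsilon$ of both.

The group $G$ acts on $\Tbar$ as a convergence group with the same limit set $\Lambda$. Thus it acts properly on $\Theta\cup\Omega$. The translates of a compact subset of $\Theta\cup\Omega$ are \emph{null}, meaning that only finitely many have diameter greater than any given positive number. For $\gamma\ne1$, the group $\langle\gamma\rangle$ acts properly and cocompactly on $\Tbar\setminus\{\gamma^\pm\}$, and the stabilizer of either fixed point is the maximal cyclic subgroup containing $\gamma$.

For $x\in\Theta$, the sets $g\langle\gamma\rangle x$, indexed by cosets of $\langle\gamma\rangle$, are also null. Indeed, choose coset representatives $g$ with $g^{-1}o$ in a fixed compact subset of $\Tbar\setminus\{\gamma^\pm\}$. No sequence of them has $\gamma^\pm$ as its repelling point.

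A conformal structure on $S^2$ gives a homeomorphism $\Theta\cong\Hyp^3\times\SO(3)$, which is not equivariant. Let $\beta\colon\Theta\to\Hyp^3$ be the projection. Each point of $S^2$ has a basis of \emph{standard neighborhoods}, which meet $\Theta$ in the preimage of a half-space. This preimage is connected and has $H_1=\Z/2$ and $H_2=0$.

We regard each $h\in G$ as a viewpoint and put $d_h(x,y)=d(h^{-1}x,h^{-1}y)$. A set is \emph{$\epsilon$--small from $h$} if its $d_h$--diameter is at most $\epsilon$. If $H$ is a trivial or maximal cyclic subgroup, we also use the $H$--invariant metric $D=\sup_{a\in H}d_a$. The next lemma is the analogue of Behrstock's inequality \cite{Beh}.

\begin{lem}
\label{lem:Behrstock}
Given $H$ and $\eta>0$, there is a finite symmetric set $F\subset G$, containing $1$, with the following properties.
\begin{enumerate}
\item\label{B1} If $k\notin F$ and $x\in\Tbar$, then $d(x,ko)<\eta$ or $d_k(x,o)<\eta$.
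\item\label{B2} If $k\notin F$ and $x\in\Tbar$, then $d(x,k^-)<\eta$ or $d(kx,k^+)<\eta$.
\item\label{B3} For $k\notin HFH$ there are sets $B_k\supseteq kHo$ of $D$--diameter at most $\eta$ such that $B_k\cup kB_{k^{-1}}=\Tbar$ and $B_{akb}=aB_k$ for $a,b\in H$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose (\ref{B1}) fails for distinct elements $k_n$ and points $x_n$. Pass to a collapsing subsequence. Then $k_no$ tends to the attracting point and $k_n^{-1}o$ to the repelling point. Since $k_n^{-1}x_n$ stays away from the latter, $x_n$ tends to the former, a contradiction.

Now take $F$ satisfying (\ref{B1}) for $\eta'=\eta/4$, and let $k\notin F$. If $d(ko,k^{-1}o)\ge2\eta'$, then $k^{\pm1}$ maps the $\eta'$--ball about $k^{\pm1}o$ into itself. Otherwise apply (\ref{B1}) to the fixed points of $k$. In both cases $d(k^\pm,k^{\pm1}o)\le3\eta'$, and (\ref{B2}) follows from (\ref{B1}) applied to $kx$.

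Enlarge $F$ so that $kHo$ has diameter less than $\eta'$ for $k\notin FH$. Let $B_k$ be the set of $x$ such that $d_a(x,kHo)<\eta'$ for all $a\in H$. Only the covering property needs proof. If $x\notin B_k$, there is $a\in H$ with $d_a(x,kbo)\ge\eta'$ for all $b\in H$. By (\ref{B1}) we have $d_{kb}(x,ao)<\eta'$ for all $b\in H$, so $k^{-1}x\in B_{k^{-1}}$.
\end{proof}

A sequence of points can make a large excursion in small steps from only linearly many viewpoints. This statement is reminiscent of a counting lemma of Benjamini--Schramm \cite{BS}, but it needs no doubling hypothesis.

\begin{lem}[Slow excursions]
\label{lem:slow}
For each $\epsilon>0$ there is $C$ with the following property. Given $x_0,\dots,x_N\in\Tbar$, there are at most $CN$ elements $h\in G$ for which some $m$ satisfies $d_h(x_0,x_m)>6\epsilon$ and $d_h(x_i,x_{i+1})\le\epsilon$ for all $i<m$.
\end{lem}

\begin{proof}
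Take $F$ from Lemma~\ref{lem:Behrstock} with $\eta=\epsilon/4$. The group $G$ is a union of $|F|$ sets in each of which $h^{-1}h'\notin F$ for $h\ne h'$. So it suffices to show that a finite family $\mathcal H$ of elements as in the statement, separated in this way, has at most $N$ members.

Put $S_j(h)=\{x\mid d_h(x,x_0)>j\epsilon\}$. Say that $h'$ is \emph{below} $h$ if $S_1(h')$ has $d_h$--diameter less than $\epsilon$. Of any two members of $\mathcal H$, one is below the other. Indeed, by Lemma~\ref{lem:Behrstock}(\ref{B1}) we may assume $d_{h'}(x_0,ho)<\eta$. Then each $x\in S_1(h')$ has $d_{h'}(x,ho)\ge\eta$, and hence $d_h(x,h'o)<\eta$.

For each $h\in\mathcal H$ choose an interval $I(h)\subseteq[0,N]$ with integer endpoints such that the points $x_i$ with $i\in I(h)$ lie in $S_3(h)$ and form a set of $d_h$--diameter greater than $\epsilon$.

\textbf{Claim:} If $\mathcal K\subseteq\mathcal H$ is nonempty and $\bigcup_{h\in\mathcal K}I(h)$ is connected, then the corresponding points all lie in $S_2(h_0)$ for some $h_0\in\mathcal K$.

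Choose $h_0\in\mathcal K$ with $S_1(h_0)$ maximal under inclusion. By induction, the points of each component of the union of the other intervals lie in some $S_2(h)$ with $h\in\mathcal K\setminus\{h_0\}$. One of these points also lies in $S_3(h_0)$. If $h_0$ were below $h$, then $S_1(h_0)$ would be a proper subset of $S_1(h)$. So $h$ is below $h_0$, and $S_1(h)\subseteq S_2(h_0)$. This proves the claim.

By the claim, $I(h)$ is not covered by the intervals $I(h')$ with $h'$ below $h$. Assign to $h$ a step $[i,i+1]\subseteq I(h)$ lying in none of them. This assignment is injective.
\end{proof}

A \emph{slice} of $\Theta$ is an annulus obtained by fixing two of the three coordinates.

\begin{lem}
\label{lem:slice}
For each $\epsilon>0$ there is a compact set $K\subset M$ such that any connected subset of a slice whose image misses $K$ is $\epsilon$--small from every $h\in G$.
\end{lem}

\begin{proof}
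By equivariance we may take $h=1$. Let $\rho=\rho(\epsilon/2)$, and let $K$ be the image of the set of triples whose coordinates are pairwise at least $\rho/2$ apart. If the two fixed coordinates are within $\rho$ of each other, the whole slice is $\epsilon$--small. Otherwise, on the given connected set, the free coordinate stays within $\rho/2$ of one and the same fixed coordinate.
\end{proof}

\section{Ends of the space of triples}
\label{sec:ends}

The goal of this section is to attach a closed surface to each end of $M$. The argument is adapted from \cite{KK}, where the space acted on has bounded geometry. Coefficients are rational unless stated otherwise.

Suppose $G$ is one ended and has a finite classifying space, and $M$ is not compact. Exhaust $M$ by compact connected submanifolds $N_1\subset N_2\subset\cdots$ of codimension zero, with no relatively compact complementary components \cite{KS}. Let $W_i\subset\Theta$ be the preimage of $M\setminus N_i$.

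\begin{prop}
\label{prop:ends}
After passing to a subsequence of the $N_i$, the following hold.
\begin{enumerate}
\item\label{E1} The maps $\pi_0(W_{i+1})\to\pi_0(W_i)$ are bijective, and $\widetilde H_0(W_i)\cong H^2(G;\Q G)$ as $G$--modules. In particular, $M$ has finitely many ends.
\item\label{E2} The maps $H_1(W_{i+1})\to H_1(W_i)$ are zero.
\item\label{E3} The stabilizer of each component of $W_i$ is the fundamental group of a closed orientable hyperbolic surface. These surfaces $\Sigma_E$, one for each end, satisfy $\sum_E\chi(\Sigma_E)=2\chi(G)$.
\end{enumerate}
\end{prop}

\begin{proof}
There is a homotopy fibration $\Theta\to M\to BG$. Its fiber is a rational homology $3$--sphere, and $G$ acts trivially on the homology of the fiber since $\Homeo^+(S^2)$ is connected. If $n=\operatorname{cd}_\Q G$, then $H^{n+3}(M;\Q G)\cong H^n(G;\Q G)\ne0$. As $M$ is an open $6$--manifold, $n\le2$. Hence a generator of $H^3(\Theta)$ extends to a class $\kappa\in H^3(M)$. For every subgroup $H\le G$ and every $\Q H$--module $V$, the Leray--Hirsch theorem gives
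\begin{equation}
\label{eq:LH}
 H^k(\Theta/H;V)\cong H^k(H;V)\oplus H^{k-3}(H;V)\,\kappa ,
\end{equation}
and similarly in homology. Since $G$ is one ended, $H^k(M;\Q G)$ is $H^2(G;\Q G)$ for $k=2,5$ and is zero otherwise.

The base and fiber are homotopy finite, so $M$ is too. Thus the identity of $M$ is homotopic to a map into a compact set. After passing to a subsequence, it follows that $H^k(M;\Q G)$ injects into $H^k(N_i;\Q G)$, with the same image as $H^k(N_{i+1};\Q G)$. Lefschetz duality identifies $H^k(N_i;\Q G)$ with $H_{6-k}(\Theta,W_i)$. So the tower $H_j(\Theta,W_i)$ is pro-isomorphic to $H^2(G;\Q G)$ for $j=1,4$, and its maps are zero for all other $j$. The maps on $\pi_0(W_i)$ are surjective, so the long exact sequence gives (\ref{E1}) and (\ref{E2}). It also shows that $H_j(W_i)$ is pro-zero for $j\ne0,3$.

By \eqref{eq:LH}, cap product with $\kappa$ is a pro-isomorphism $H_4(\Theta,W_i)\to H_1(\Theta,W_i)$. By the five lemma it is also a pro-isomorphism $H_3(W_i)\to H_0(W_i)$, and this map respects components. Fix nested components $U_i\subseteq W_i$. By (\ref{E1}) they have a common stabilizer $H$. We have shown that the inclusions $U_i\to\Theta$ induce a pro-isomorphism on homology. By the Cartan--Leray spectral sequence, for every $\Q H$--module $V$ the tower $H_*(U_i/H;V)$ is pro-isomorphic to $H_*(\Theta/H;V)$, and $\varinjlim H^*(U_i/H;V)=H^*(\Theta/H;V)$.

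Now $\overline U_1/H$ is an oriented $6$--manifold with compact boundary and one end. Comparing Poincar\'e duality with compact supports and with closed supports identifies $\varinjlim H^k(U_i/H;V)$ with the Steenrod homology of the end in degree $5-k$ (see \cite{HR}). Since the homology towers are stable, the latter group is $H_{5-k}(\Theta/H;V)$. By \eqref{eq:LH}, we obtain natural isomorphisms
\[
  H^k(H;V)\cong H_{2-k}(H;V).
\]
Hence $H$ is of type FP over $\Q$ by \cite{Bro}, and is an orientable $2$--dimensional Poincar\'e duality group over $\Q$. Such a group is virtually a closed surface group by Bowditch \cite{Bow04}. Being torsion free, $H$ is a closed orientable surface group. It is not $\Z^2$, since centralizers of loxodromic elements are cyclic.

Finally, (\ref{E1}) gives an exact sequence
\[
  0\to H^2(G;\Q G)\to\bigoplus_E\Q[G/\pi_1\Sigma_E]\to\Q\to0 .
\]
Since $H_j\bigl(G;H^2(G;\Q G)\bigr)\cong H^{2-j}(G)$, taking Euler characteristics of $G$--homology gives the formula.
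\end{proof}

From here until Section~\ref{sec:applications}, we assume that $G=\pi_1\Sigma$, where $\Sigma=\Hyp^2/G$ is a closed orientable surface. Then $H^6(M)=0$, so $M$ is not compact. Also $H^2(G;\Q G)$ is the trivial module $\Q$, so $M$ has two ends, which we call \emph{upper} and \emph{lower}. Choose a proper \emph{height} function $\hgt\colon M\to\R$ that tends to $+\infty$ at the upper end and to $-\infty$ at the lower end. Choose an equivariant map $\pi\colon\Theta\to\Hyp^2$. Together they give a proper equivariant map
\[
  \Pi=(\pi,\hgt)\colon\Theta\to\Hyp^2\times\R .
\]

\begin{lem}
\label{lem:degree}
The restriction of $\Pi$ to $\Hyp^3\times\{1\}\subset\Theta$ has nonzero degree. The map $\pi$ induces an isomorphism $H_2(M)\to H_2(\Sigma)$, and every neighborhood of either end carries a generator of $H_2(M)$.
\end{lem}

\begin{proof}
Let $\xi\in H^1_c(M)$ be the pullback of a generator of $H^1_c(\R)$. It is nonzero because it separates the ends. Its Poincar\'e dual therefore generates $H_5(M)\cong\Q$, and is carried by $\hgt^{-1}(I)$ for any open interval $I$. Capping with $\kappa$ and using \eqref{eq:LH} gives the second assertion.

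If $\omega$ generates $H^2(\Sigma)$, then $\pi^*\omega\smile\kappa$ generates $H^5(M)$, so $\pi^*\omega\smile\xi\ne0$ in $H^3_c(M)$. This class is the image of the $\Pi$--pullback of a generator of $H^3_c(\Hyp^2\times\R)$. That pullback is therefore nonzero in $H^3_c(\Theta)\cong H^3_c(\Hyp^3)$.
\end{proof}

\section{The ending lamination}
\label{sec:lamination}

In this section we show that an end which is not geometrically finite determines a measured lamination. We refer to \cite{Bon} for geodesic currents. We use the same symbol for a current and for the corresponding invariant measure on the unit tangent bundle of $\Sigma$.

\subsection{Geodesics that close up}

Fix a bounded Borel fundamental domain $P\subset\Hyp^2$ and a point $x_*\in P$. For $x\in hP$ put $\hat x=ho$, and read ``small from $x$'' as ``small from $h$.'' Given a geodesic or geodesic segment $\sigma$, join the successive points $\hat x$, for $x\in\sigma$, by translates of finitely many fixed paths. This gives a path $\hat\sigma$ in $\Theta$ whose image under $\Pi$ stays a bounded distance from $\sigma\times\{0\}$. Since translates of compact sets are null, bounded changes to $\hat\sigma$ made far from $o$ are negligible in the metric $d$.

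\begin{lem}
\label{lem:tails}
For all $\epsilon,\delta>0$ there is $R$ with the following property. Let $\sigma$ be a geodesic segment of length $L$. For all but at most $\delta L$ elements $h\in G$, each component $\sigma'$ of $\sigma\setminus B(hx_*,R)$ has $\hat\sigma'$ $\epsilon$--small from $h$.
\end{lem}

\begin{proof}
Let $C$ be given by Lemma~\ref{lem:slow} for $\epsilon/16$, and put $s=2C/\delta$. Choose $R$ so that segments of length at most $s$ outside $B(x_*,R)$ have image of diameter at most $\epsilon/16$. Each $\sigma'$ is an initial or a terminal segment of $\sigma$. Apply Lemma~\ref{lem:slow} to points spaced $s$ apart along $\sigma$, once starting from each endpoint.
\end{proof}

A geodesic $\ell$ \emph{closes up} at $p\in S^2$ if both ends of $\hat\ell$ converge to $p$. Let $V_\ell=\ell\times[0,\infty)$, a half-plane in $\Hyp^2\times\R$ with boundary $\ell\times\{0\}$.

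Suppose $\ell$ closes up at $p$, and $\ell'$ is a geodesic crossing $\ell$ such that $\hat\ell'$ does not accumulate at $p$. Choose a standard neighborhood $O$ of $p$ whose image under $\Pi$ misses the unit neighborhood of $\partial V_{\ell'}$. Join the two ends of $\hat\ell$ by a path in $O\cap\Theta$. Let $j(\ell,\ell')$ be the intersection number of the image of this path with $V_{\ell'}$, an integer defined up to sign. It does not depend on the path, because $H_1(O\cap\Theta;\Z)$ is finite. It does not depend on the endpoints once they are far enough out, because the ends of $\ell$ diverge from $\ell'$.

\begin{lem}[Linking]
\label{lem:linking}
If $\ell$ and $\ell'$ cross and close up at distinct points, then $j(\ell,\ell')+j(\ell',\ell)$ is odd.
\end{lem}

\begin{proof}
Choose disjoint standard neighborhoods $O$ and $O'$ of the two points as above. Let $S$ be a large round sphere in $\Hyp^3\times\{1\}$. It meets $O$ and $O'$ in disjoint discs $\Delta$ and $\Delta'$. The map $\Pi|S$ misses a large ball about the crossing point, and its degree $n$ about that ball is nonzero by Lemma~\ref{lem:degree}.

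Perturb $\Pi|S$ slightly into general position. The preimages of $V_\ell$ and $V_{\ell'}$ are $1$--chains $C$ and $C'$ in $S$. Since $V_\ell\cap V_{\ell'}$ is a vertical ray, $C\cdot C'=\pm n$. Points of $\partial C$ map near $\ell\times\{0\}$, so they are a bounded distance from far out points of $\hat\ell$. They therefore lie in $\Delta$ when $S$ is large. Those belonging to one end of $\ell$ have total multiplicity $n$, and those belonging to the other have total multiplicity $-n$. Thus $\partial C=\partial B$ for a chain $B$ in $\Delta$, and $B\cdot C'=\pm n\,j(\ell,\ell')$. Similarly $\partial C'=\partial B'$ for a chain $B'$ in $\Delta'$, with $C\cdot B'=\pm n\,j(\ell',\ell)$.

The cycles $C-B$ and $C'-B'$ have intersection number zero in the sphere, and $B\cdot B'=0$. Hence $C\cdot C'=B\cdot C'+C\cdot B'$. Divide by $n$.
\end{proof}

\subsection{Upper currents}

\begin{defn}
\label{defn:upper}
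A current is \emph{upper} if it is the limit of the normalized length measures of geodesic segments $\sigma_n=[a_n,b_n]$, of lengths $L_n\to\infty$, for which there are paths $c_n=c_n'c_n''c_n'''$ in $\Theta$ from $\hat a_n$ to $\hat b_n$ such that
\begin{enumerate}
\item the height is positive on $c_n''$;
\item $\pi(c_n')$ and $\pi(c_n''')$ have diameter $o(L_n)$;
\item for some $\epsilon_n\to0$, the proportion of points of $\sigma_n$ from which $c_n$ is $\epsilon_n$--small tends to $1$.
\end{enumerate}
\emph{Lower} currents are defined in the same way, with negative height on $c_n''$.
\end{defn}

\begin{lem}
\label{lem:exists}
If the upper end is not geometrically finite, an upper current exists. If $(\alpha_n)$ exits the upper end, every limit of the normalized closed geodesics $\alpha_n$ is upper. The same statements hold for the lower end.
\end{lem}

\begin{proof}
Suppose that for each $n$ there is a compact set $K_n\subset\Theta$ with the following property: for infinitely many $g$, some path of positive height joins $K_n$ to $gK_n$ and is $\epsilon_n$--small from every viewpoint, where $\epsilon_n\to0$. Fix $a_n\in\Hyp^2$ and put $b_n=ga_n$. Use such a path as $c_n''$, and choose $c_n'$ and $g^{-1}c_n'''$ in a compact set that does not depend on $g$. This compact set is $\epsilon_n$--small from all but finitely many viewpoints. So the conditions of Definition~\ref{defn:upper} hold if $g$ is taken long enough for each $n$.

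If $(\alpha_n)$ exits the upper end, Lemma~\ref{lem:slice} provides such paths in $A(\alpha_n)$, with $g$ a power of $\alpha_n$. Taking $a_n$ on the axis of $\alpha_n$ proves the second assertion.

For the first, note that any two triples are joined by a \emph{zigzag} of at most six paths, each contained in a slice: move the coordinates one at a time to those of a generic third triple. If both triples are close to $p\in S^2$, the zigzag can be kept close to $p$ by first moving any coordinate that is far from $p$.

Let $(t_i)$ be a sequence with $\hgt t_i\to+\infty$, no subsequence of which has translates converging into $\Omega$. Given $\epsilon$, choose $R>0$ larger than the height of $o$ and of the set $K$ of Lemma~\ref{lem:slice}. Let $y_i$ be the first point of height $R$ on a zigzag from $t_i$ to $o$. Translate so that the $y_i$ lie in a compact fundamental set for $\hgt^{-1}(R)$, and pass to a subsequence with $t_i\to p$. Then $p\in\Lambda$, so there are $g_i\in G$ with $g_io\to p$. Choose zigzags from $t_i$ to $g_io$ that converge to $p$, and let $z_i$ be their first points of height $R$. The $z_i$ leave every compact subset of $\Theta$. By Lemma~\ref{lem:slice}, the path from $y_i$ through $t_i$ to $z_i$ is $12\epsilon$--small from every viewpoint. The first paragraph now applies.
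\end{proof}

\begin{lem}
\label{lem:parity}
Let $\mu$ be an upper or a lower current. Then $\mu$--almost every geodesic $\ell$ closes up at a point $p(\ell)$, and each fiber of $p$ has measure zero. For almost every $\ell$, the number $j(\ell,\ell')$, whenever it is defined, is odd if $\mu$ is upper and even if $\mu$ is lower.
\end{lem}

\begin{proof}
Fix $\delta>0$, and let $R_m$ be given by Lemma~\ref{lem:tails} for $1/m$ and $2^{-m}\delta$. Let $X_n$ be the set of $x\in\sigma_n$, say with $x\in hP$, such that
\begin{itemize}
\item $x$ is at least $\delta L_n$ from both endpoints of $\sigma_n$,
\item $c_n$ is $\epsilon_n$--small from $h$, and
\item $h$ is not exceptional in Lemma~\ref{lem:tails} for any $m$.
\end{itemize}
These points make up a proportion $1-O(\delta)-o(1)$ of $\sigma_n$. So the set of accumulation points, as $n\to\infty$, of their tangent vectors has $\mu$--measure $1-O(\delta)$.

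Since $\delta$ is arbitrary, for almost every $\ell$ we may translate and pass to a subsequence so that $\sigma_n\to\ell$ and $X_n$ meets $P$, for some fixed $\delta$. We may also assume that $c_n$ shrinks to a point $p$. Given a neighborhood $O$ of $p$, there is then a radius $t$ such that, for large $n$, the set $O$ contains $c_n$ and the two parts of $\hat\sigma_n$ lying over the complement of $B(x_*,t)$. It follows that $\ell$ closes up at $p$.

To compute $j(\ell,\ell')$, take $t$ and then $n$ large. Travel from one end of $\hat\ell$ out along $\hat\sigma_n$ to $\hat a_n$, along $c_n$, and back along $\hat\sigma_n$ to the other end of $\hat\ell$. The points $a_n$ and $b_n$ lie on opposite sides of $\ell'$, at distance at least $\delta L_n-O(1)$ from it. So only the image of $c_n''$ can meet $V_{\ell'}$. This image crosses $\ell'\times\R$ once algebraically, entirely at positive height or entirely at negative height. This gives the parity.

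Finally, suppose the geodesics that meet $P$ and close up at some $p$ have positive measure. By Poincar\'e recurrence, one of them passes through translates $gP$ with $gp=p$ at arbitrarily large positive and negative times. The stabilizer of $p$ is then infinite cyclic, and the geodesic is its axis. But an axis does not close up, as its ends converge to the two fixed points.
\end{proof}

\begin{prop}
\label{prop:lamination}
Any two upper currents have intersection number zero. In particular, an upper current is a measured lamination without closed leaves.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:parity}, almost every crossing pair $(\ell,\ell')$ closes up at distinct points and has both $j(\ell,\ell')$ and $j(\ell',\ell)$ odd. By Lemma~\ref{lem:linking} there are no such pairs. A current of self-intersection zero is a measured lamination \cite{Bon}. A closed leaf would be an axis of positive measure, and axes do not close up.
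\end{proof}

\section{Simple curves that exit the end}
\label{sec:simple}

Let $\lambda$ be a minimal component of an upper current, normalized to have length one. Let $Y$ be the compact surface with geodesic boundary that $\lambda$ fills. Choose simple closed geodesics $\alpha_n$ in the interior of $Y$ with $\alpha_n/|\alpha_n|\to\lambda$, where $|\alpha_n|$ denotes length. Then $|\alpha_n|\to\infty$.

The goal of this section is to show that $Y=\Sigma$ and that $(\alpha_n)$ exits the upper end. We first show that only sublinearly many conjugates of $\alpha_n$ have well separated fixed points. We then improve ``sublinearly many'' to ``none.''

\begin{lem}
\label{lem:sublinear}
For each $\epsilon>0$, the number of conjugates $\alpha$ of $\alpha_n$ with $d(\alpha^-,\alpha^+)>\epsilon$ is $o(|\alpha_n|)$.
\end{lem}

\begin{proof}
Fix $\delta$ and take $R$ from Lemma~\ref{lem:tails} for $\epsilon/4$ and $\delta$. Apply that lemma to longer and longer segments of the axis of $\alpha_n$. We find that, for all but $\delta|\alpha_n|$ of the lifts $\ell$ of $\alpha_n$, each component of $\ell\setminus B(x_*,R)$ has image of diameter at most $\epsilon/4$.

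Consider a nonexceptional lift whose fixed points are more than $\epsilon$ apart. It meets $B(x_*,R)$. For every $t>R$, its two points at distance $t$ from $x_*$ have images at least $\epsilon/2$ apart. Almost every leaf of $\lambda$ closes up, so the closure of the set of geodesics with these two properties has $\lambda$--measure tending to zero as $t\to\infty$. Since $\alpha_n/|\alpha_n|\to\lambda$, there are $o(|\alpha_n|)$ such lifts. As $\delta$ is arbitrary, the lemma follows.
\end{proof}

Triangulate $Y$ with one vertex on $\alpha_n$ and one on each boundary component, so that $\alpha_n$ is an edge. The number of edges is bounded in terms of $\Sigma$. Lift the triangulation to the universal cover $\widetilde Y\subseteq\Hyp^2$, and \emph{label} its vertices $\pi_1Y$--equivariantly by points of $\Theta$. We require that the vertices on the axis of a conjugate $\alpha$ of $\alpha_n$ have labels in $A(\alpha)$, and that the labels on $\partial\widetilde Y$ do not depend on $n$.

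\begin{prop}
\label{prop:deep}
We have $Y=\Sigma$. Moreover, the supremum of $d(x,y)$ over all pairs of labels $x,y$ of adjacent vertices tends to zero as $n\to\infty$.
\end{prop}

\begin{proof}
We treat two cases together. In the \emph{closed case} $Y=\Sigma$, let $H$ be trivial. In the \emph{bounded case}, let $H$ be the stabilizer of a component $L$ of $\partial\widetilde Y$, and let $Q$ be the half-plane beyond $L$. Recall that $D=\sup_{a\in H}d_a$. For a coset $u=gH$, write $D_u(x,y)=D(g^{-1}x,g^{-1}y)$. All cosets below lie in $\pi_1Y$.

Fix a small $\epsilon>0$, put $\eta=\epsilon/3$, and take $F$ from Lemma~\ref{lem:Behrstock}. Call an edge \emph{long} if its labels are more than $\epsilon$ apart in the metric $D$, and \emph{short} otherwise. For each $n$ there are finitely many $H$--orbits of long edges.

Let $\mathcal R$ be the union of the cells that can be reached from a base cell by crossing only long edges. In the closed case, the base cell is any triangle with a long edge; if there is none, all edges are short and we are done for this $\epsilon$. In the bounded case, the base cell is $Q$. Let $\mathcal E$ be the set of long edges of $\mathcal R$. Both $\mathcal R$ and $\mathcal E$ are $H$--invariant, and $\mathcal R$ contains finitely many $H$--orbits of triangles.

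\textbf{Claim 1:} For $n$ large, if $k\in\pi_1Y\setminus H$ and $\mathcal E\cap k\mathcal E\ne\varnothing$, then $k\notin HFH$. Also, $\mathcal E$ contains no edge of $\partial\widetilde Y\setminus L$.

For $n$ large, no nontrivial power of a conjugate $\alpha$ of $\alpha_n$ lies in $F$. By Lemma~\ref{lem:Behrstock}(\ref{B2}), after the first label on the axis of $\alpha$ that is not within $\eta$ of $\alpha^-$, all labels are within $\eta$ of $\alpha^+$. So the axis has at most two edges with labels more than $\epsilon$ apart in the metric $d$. It has none unless $d(\alpha^-,\alpha^+)>\rho(\epsilon/2)$. By Lemma~\ref{lem:sublinear}, the number $m_n$ of $H$--orbits of long edges lying over $\alpha_n$ is $o(|\alpha_n|)$.

Let $e\in\mathcal E\cap k\mathcal E$. In the closed case, a dual path from $k^{-1}e$ to $e$ through distinct long edges shows that $i(k,\alpha_n)\le m_n$. For each of the finitely many nontrivial $k\in F$, however, $i(k,\alpha_n)/|\alpha_n|\to i(k,\lambda)>0$.

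In the bounded case, each edge of $\mathcal E$ can be reached from $L$ by crossing at most $m_n$ lifts of $\alpha_n$. So at most $2m_n$ lifts separate $L$ from $kL$. Since $\lambda$ fills $Y$, the number of lifts separating two fixed boundary lines is at least a positive multiple of $|\alpha_n|$ for large $n$. This excludes the finitely many nontrivial double cosets in $HFH$. Finally, the sets of labels on the boundary lines form a null family that does not depend on $n$. So only finitely many $H$--orbits of boundary lines contain long edges, and the same count shows that those other than $L$ are not reached. This proves Claim~1.

\textbf{Claim 2:} There is $K$, depending only on $\Sigma$, such that for $n$ large the labels of $\mathcal R$ lie in the $H$--translates of $K$ sets of $D$--diameter at most $3\epsilon$.

Say that a coset $u$ \emph{uses} the edges of $u\mathcal E$. Each edge is used by finitely many cosets. Suppose distinct cosets $u=gH$ and $u'=g'H$ use a common edge. By Claim~1 we may put $B(u,u')=gB_{g^{-1}g'}$. This set contains $u'o$ and has $D_u$--diameter at most $\eta$, and $B(u,u')\cup B(u',u)=\Tbar$.

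We order the cosets using an edge, as in \cite{BBF}. Let $x,y$ be the labels of the edge. Each of $B(u,u')$ and $B(u',u)$ contains at most one of $x,y$, and hence exactly one. Say that $u'$ is \emph{closer to $x$} than $u$ if $x\in B(u,u')$. This is a total order. Otherwise there would be three cosets with
\[
 x\in B(u,u')\cap B(u',u''),\qquad y\in B(u,u'')\cap B(u',u).
\]
A point of $u''o$ would then be within $\eta$ of $y$ for $D_u$, and within $\eta$ of $x$ for $D_{u'}$. As $2\eta<\epsilon$, it could lie in neither $B(u,u')$ nor $B(u',u)$, which is impossible. Mark points along each edge equivariantly, one for each coset using it, in this order.

Now consider a triangle with labels $x,y,z$. Suppose $u$ uses $xy$ and $xz$, and $u'$ uses one of these edges and is closer to $x$ than $u$. Then $x\in B(u,u')$, so $y$ and $z$ lie in $B(u',u)$. Hence $u'$ does not use $yz$, and all of its marked points lie in the corner at $x$ cut off by $u$. It follows that the marked points of different cosets are unlinked in the boundary of the triangle. We may therefore join the points of each coset by a star inside the triangle, so that the stars are pairwise disjoint.

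Do this equivariantly. For each $u$ we obtain a connected graph, where in the bounded case we include the line $uL$. These graphs are pairwise disjoint, so they project to a single embedded graph in $Y$. The segments between consecutive marked points on edges project to arcs with disjoint interiors that meet this graph only at their endpoints. In the closed case, collapse a maximal tree of the graph. In the bounded case, collapse the components of a maximal forest rooted on the boundary circle. The arcs become simple loops at one point, or simple arcs ending on that circle, still with disjoint interiors. The number of their homotopy classes is bounded in terms of $\Sigma$. Thus consecutive cosets $gH$ and $g'H$ give only boundedly many double cosets $Hg^{-1}g'H$.

Let $x$ be a label of an edge of $\mathcal E$. The coset $H$ is the closest one to $x$ for at most one $H$--orbit of lifts of each oriented edge of $Y$. In all other cases $x\in B(H,u')$, where $u'$ is the next coset toward $x$. By the previous paragraph, these sets lie in boundedly many $H$--orbits. Every remaining vertex of a triangle of $\mathcal R$ is joined by a short edge to an endpoint of an edge of $\mathcal E$, and the vertices of $L$ form a single $H$--orbit. This proves Claim~2.

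Since $K$ does not depend on $\epsilon$, we may now choose $\epsilon$ small in terms of $K$. Note that every edge in the frontier of $\mathcal R$ is short.

\textbf{Claim 3:} The bounded case does not occur.

The group $H$ acts freely, properly and cocompactly on the complement of its fixed points. So there is $c>0$ with $D(x,ax)\ge c$ for all $x\in\Theta$ and all nontrivial $a\in H$. The frontier of $\mathcal R/H$ in the annulus $\Hyp^2/H$ is a cycle homologous to the core. Hence some path of short edges of $\mathcal R$ joins a vertex to a nontrivial $H$--translate of itself. Its labels run through a chain of the sets in Claim~2, with consecutive sets at most $\epsilon$ apart. A shortest such chain joining two distinct translates of one of the $K$ sets has at most $K+1$ terms. Thus $c\le4(K+1)\epsilon$, which is false for small $\epsilon$.

We finish with the closed case. Here $\mathcal R$ is compact. Its outer frontier is a connected graph of short edges, so by Claim~2 its labels form a set $Z$ of diameter at most $4K\epsilon$. Let $v$ be the label of any other vertex of $\mathcal R$, lying on the axis of $\alpha$. This axis meets the outer frontier in both directions, so $\alpha^{-i}v$ and $\alpha^jv$ lie in $Z$ for some $i,j>0$.

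If $d(\alpha^-,\alpha^+)\le(4K+1)\epsilon$, then $A(\alpha)$ has diameter tending to zero with $\epsilon$, and it contains both $v$ and a point of $Z$. Otherwise apply Lemma~\ref{lem:Behrstock}(\ref{B2}) to $\alpha^{i+j}$. By symmetry we may assume $d(\alpha^jv,\alpha^+)<\eta$. Then $d(\alpha^{-i}v,\alpha^-)\ge\eta$, and the same lemma applied to $\alpha^i$ gives $d(v,\alpha^+)<\eta$. In both cases the distance from $v$ to $Z$ is bounded by a quantity tending to zero with $\epsilon$. Every long edge lies in some such $\mathcal R$, and the lower bound on $n$ does not depend on $\mathcal R$. The proposition follows.
\end{proof}

\begin{cor}
\label{cor:exit}
The sequence $(\alpha_n)$ exits the upper end. The labeling extends to an equivariant map of the $1$--skeleton into $\Theta$ such that, as $n\to\infty$, the images of the edges have diameters tending uniformly to zero, approach $\Lambda$ uniformly, and have heights tending uniformly to $+\infty$.
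\end{cor}

\begin{proof}
As in Claim~1, the labels on the axis of $\alpha$ pass from near $\alpha^-$ to near $\alpha^+$ in at most two steps. So Proposition~\ref{prop:deep} shows that $d(\alpha^-,\alpha^+)\to0$ uniformly over all conjugates $\alpha$ of $\alpha_n$. Thus the connected sets $A(\alpha_n)$ leave every compact subset of $M$. If a subsequence exited the lower end, then $\lambda$ would be lower by Lemma~\ref{lem:exists}. For a typical leaf $\ell$ and an axis $\ell'$ crossing it, Lemma~\ref{lem:parity} would make $j(\ell,\ell')$ both odd and even.

Map each edge on an axis into the corresponding annulus. Any other edge has labels $(p,q,z)$ and $(p',q',z')$, where $p,q$ and $p',q'$ are the fixed points of distinct conjugates of $\alpha_n$. These four points of $\Lambda$ are distinct and uniformly close together. Join the labels by paths in slices through the triples
\[
 (p,q,q'),\quad(p',q,q'),\quad(p',q,p),\quad(p',q',p).
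\]
At all times two coordinates are among the four points, which gives the first two properties. So the image of the $1$--skeleton leaves every compact subset of $M$. It is connected and meets $A(\alpha_n)$, so it converges to the upper end.
\end{proof}

\section{Degenerate ends and the ordinary set}
\label{sec:ordinary}

In this section we fill in the triangles of Corollary~\ref{cor:exit} and use the resulting cycles to rule out wandering domains.

\begin{prop}
\label{prop:noOmega}
If an upper current exists, then no point of $\Omega$ faces the upper end.
\end{prop}

\begin{proof}
Suppose $w\in\Omega$ faces the upper end. Let $r\subset\Hyp^3$ be the ray from a point $0$ to $w$. The set $\beta^{-1}(r)$ has compact closure in $\Theta\cup\Omega$, and the height is bounded below on it.

For a $2$--cycle $Z$ in $\Theta$ that misses $\beta^{-1}(0)$, let $\langle Z\rangle$ be the winding number of $\beta Z$ about $0$. It equals the intersection number $\beta Z\cdot r$. It also equals the value of a generator of $H^3_c(\Theta)\cong\Q$ on a chain bounded by $Z$. Fix a finite symmetric generating set of $G$. Since $G$ acts trivially on $H^3_c(\Theta)$, and by Lemma~\ref{lem:degree}, there is a compact set $K\supseteq\beta^{-1}(0)\cup\Pi^{-1}(x_*,0)$ such that every cycle $Z$ missing $K$ has two properties:
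\begin{itemize}
\item $\langle sZ\rangle=\langle Z\rangle$ for each generator $s$;
\item the winding number of $\Pi Z$ about $(x_*,0)$ is a fixed multiple of $\langle Z\rangle$.
\end{itemize}

Take $n$ large in Corollary~\ref{cor:exit}, and let $c_t$ be the image of the boundary of a triangle $t$. By Proposition~\ref{prop:ends}(\ref{E2}), we can choose rational chains $E_t$ equivariantly so that $\partial E_t=c_t$ and each $E_t$ is higher than every point of $K$. Their sum $E$ is an invariant cycle whose image in $M$ maps to the fundamental class of $\Sigma$.

\textbf{Claim:} $\beta E_t\cdot r=0$ for every $t$.

Choose $\epsilon>0$ so that the $2\epsilon$--ball about any point of $\Lambda$ lies in a standard neighborhood missing $K\cup\beta^{-1}(r)$. For $n$ large, each $c_t$ lies within $\epsilon$ of $\Lambda$ and bounds a rational chain $D_t$ that has diameter at most $\epsilon$, as do its images under the generators. Two fillings of $c_t$ of diameter at most $\epsilon$ are homologous in a standard neighborhood missing $K$. So the number
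\[
  \nu(t)=\langle E_t-D_t\rangle=\beta E_t\cdot r
\]
can be computed using any such filling in place of $D_t$. For a generator $s$ we get
\[
  \nu(st)=\langle s(E_t-D_t)\rangle=\nu(t).
\]
Thus $\nu$ is constant on orbits. For all but finitely many $g$, the chain $E_{gt}=gE_t$ itself has diameter at most $\epsilon$, and then $\nu(gt)=0$. This proves the claim.

By Lemma~\ref{lem:degree}, the image of $E$ in $M$ is homologous to a cycle lying lower than every point of $K\cup\beta^{-1}(r)$. Lifting to $\Theta$ gives invariant cocompact chains $E^-$ and $C$ with $\partial C=E-E^-$. Only finitely many simplices of $C$ meet $K\cup\beta^{-1}(r)$, because $w\in\Omega$. Let $C_0$ be their sum, with their coefficients in $C$. Then $\partial C_0$ misses $K$, and
\[
  \langle\partial C_0\rangle=\beta E\cdot r-\beta E^-\cdot r=0 .
\]
So $\Pi C$ has degree zero over $(x_*,0)$. But $\Pi C$ has bounded height, and its boundary consists of one cycle above height zero and one below, each of degree one over $\Hyp^2$. Its degree over $(x_*,0)$ is therefore $\pm1$, a contradiction.
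\end{proof}

\section{Applications}
\label{sec:applications}

We now assemble the preceding results to prove the statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
The group $G$ is torsion free, so all of its nontrivial elements are loxodromic. We may assume $M$ is not compact. Proposition~\ref{prop:ends} gives the first assertion. Let $E$ be an end, let $U_i\subseteq W_i$ be nested components over it, and let $H=\pi_1\Sigma_E$ be their stabilizer. The sets $U_i/H$ form a neighborhood basis both for $E$ and for an end of $\Theta/H$, which we take to be the upper end.

Let $\Omega_U$ be the set of points of $\Omega(H)$ facing that end. A point of $\Omega_U$ has a neighborhood whose intersection with $\Theta$ lies in $U_i$. For large $i$ this neighborhood misses $Go$, so the point lies in $\Omega(G)$. Conversely, every point of $\Omega(G)$ facing $E$ has a translate in $\Omega_U$. So $\Omega_U/H$ is the open and closed part of $\Omega(G)/G$ that faces $E$.

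Suppose the upper end of $\Theta/H$ is not geometrically finite. An upper current exists by Lemma~\ref{lem:exists}. Then $\Omega_U=\varnothing$ by Proposition~\ref{prop:noOmega}, and simple closed curves exit $E$ by Corollary~\ref{cor:exit}. Let $\lambda_E$ be the support of the minimal lamination $\lambda$ of Section~\ref{sec:simple}. It fills $\Sigma_E$ by Proposition~\ref{prop:deep}. By Lemma~\ref{lem:exists} and Proposition~\ref{prop:lamination}, every limit of exiting curves is a measured lamination having intersection number zero with $\lambda$. Its support is therefore $\lambda_E$.

Suppose instead that the upper end of $\Theta/H$ is geometrically finite. Then so is $E$, and $\Omega_U\ne\varnothing$. Let $w_n\in\Omega_U$. Since translates of compact subsets of $\Theta\cup\Omega(H)$ are null, there are $t_n\in U_n$ with $d_h(t_n,w_n)<1/n$ for all $h\in H$. After passing to a subsequence, some translates $h_nt_n$ converge to a point of $\Omega_U$, and the points $h_nw_n$ have the same limit. So $\Omega_U/H$ is compact.

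By geometric finiteness, every neighborhood of $\Omega_U/H$ in $(\Theta\cup\Omega(H))/H$ contains one of the connected sets $U_i/H$. Hence $\Omega_U/H$ is connected. The same argument applies to every finite index subgroup of $H$.

The limit set of $H$ is connected, because $H$ is one ended and the edges of its Cayley graph map to a null family of paths. So each component of $\Omega_U$ is a disc. The stabilizer of a component acts cocompactly on it, so it is a closed surface group and has finite index in $H$. It follows that $\Omega_U$ is a single disc, and $\Omega_U/H\cong\Sigma_E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Ahlfors}]
Pass to an orientation preserving subgroup of finite index with a finite classifying space. This does not change $\Omega$. Every point of $\Omega$ faces one of finitely many ends, and by Theorem~\ref{thm:tame} each end contributes either nothing or one closed surface to the quotient.
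\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Bers}]
By Theorem~\ref{thm:tame}, $\chi(\Omega/G)$ is the sum of the negative numbers $\chi(\Sigma_E)$ over the geometrically finite ends. By Proposition~\ref{prop:ends}(\ref{E3}) the inequality holds, with equality exactly when all ends are geometrically finite.

In that case $G$ acts cocompactly on the triples of $\Lambda$, since such triples cannot converge to a point of $\Omega$. If instead simple curves exit an end, then so do triples of $\Lambda$, and the action on these triples is not cocompact. In the absence of parabolics, cocompactness on triples of $\Lambda$ is equivalent to geometric finiteness, and it implies that $G$ is hyperbolic with boundary $\Lambda$ \cite{Bow98}. Finally, torsion-free geometrically finite convergence groups on $S^2$ are covered by Kleinian groups, by \cite[Thm.~8.4]{HW} together with the Cannon conjecture \cite{OAI}.
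\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
There are two ends, and their lifts are stabilized by the whole group. So the first assertion follows from the proof of Theorem~\ref{thm:tame}. If both ends are geometrically finite, then, as in the preceding proof, the action is geometrically finite and its limit set is a circle. Since a circle contains no Sierpi\'nski carpet, the action is conjugate to a Kleinian one by \cite[Thm.~1.2]{HW}.
\end{proof}

\begin{thebibliography}{Bow04}

\bibitem[Ahl64]{Ahl} L.V.~Ahlfors, \emph{Finitely generated Kleinian groups}, Amer. J. Math. \textbf{86} (1964), 413--429.

\bibitem[BBF15]{BBF} M.~Bestvina, K.~Bromberg, and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES \textbf{122} (2015), 1--64.

\bibitem[Beh06]{Beh} J.~Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006), 1523--1578.

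\bibitem[Bon86]{Bon} F.~Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension $3$}, Ann. of Math. \textbf{124} (1986), 71--158.

\bibitem[Bow98]{Bow98} B.H.~Bowditch, \emph{A topological characterisation of hyperbolic groups}, J. Amer. Math. Soc. \textbf{11} (1998), 643--667.

\bibitem[Bow99]{Bow99} B.H.~Bowditch, \emph{Convergence groups and configuration spaces}, in Geometric group theory down under, de Gruyter, 1999, 23--54.

\bibitem[Bow04]{Bow04} B.H.~Bowditch, \emph{Planar groups and the Seifert conjecture}, J. Reine Angew. Math. \textbf{576} (2004), 11--62.

\bibitem[Bro75]{Bro} K.S.~Brown, \emph{Homological criteria for finiteness}, Comment. Math. Helv. \textbf{50} (1975), 129--135.

\bibitem[BS01]{BS} I.~Benjamini and O.~Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. \textbf{6} (2001), no.~23.

\bibitem[CL26]{CL} D.~Calegari and I.~Loukidou, \emph{CaTherine wheels}, arXiv:2604.24619.

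\bibitem[GM87]{GM} F.W.~Gehring and G.J.~Martin, \emph{Discrete quasiconformal groups I}, Proc. London Math. Soc. \textbf{55} (1987), 331--358.

\bibitem[HR96]{HR} B.~Hughes and A.~Ranicki, \emph{Ends of complexes}, Cambridge Univ. Press, 1996.

\bibitem[HW24]{HW} G.C.~Hruska and G.S.~Walsh, \emph{Relatively hyperbolic groups with planar boundaries}, arXiv:2405.20428.

\bibitem[KK05]{KK} M.~Kapovich and B.~Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. \textbf{69} (2005), 279--352.

\bibitem[KS77]{KS} R.C.~Kirby and L.C.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton Univ. Press, 1977.

\bibitem[KS89]{KSh} R.S.~Kulkarni and P.B.~Shalen, \emph{On Ahlfors' finiteness theorem}, Adv. Math. \textbf{76} (1989), 155--169.

\bibitem[MS89]{MS} G.J.~Martin and R.K.~Skora, \emph{Group actions of the $2$--sphere}, Amer. J. Math. \textbf{111} (1989), 387--402.

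\bibitem[MW26]{MW} Y.~Minsky and T.~Wang, \emph{Ending currents of hyperbolic group actions}, arXiv:2610.18887.

\bibitem[Ope26]{OAI} OpenAI, \emph{A modulus proof of Cannon's conjecture}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Thu79]{Thu} W.P.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[Tuk94]{Tuk} P.~Tukia, \emph{Convergence groups and Gromov's metric hyperbolic spaces}, New Zealand J. Math. \textbf{23} (1994), 157--187.

\end{thebibliography}
\end{document}
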